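\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{assumption}[thm]{\bf Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Optimal regularity in high dimensions]{Optimal regularity and focusing asymptotics for the porous medium equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the optimal H\"older exponent of nonnegative solutions of the porous medium equation for every $m>1$, in all sufficiently high dimensions. The precise condition is $d\min(1,m-1)^2\ge C_0\log d$, with $C_0$ universal. The optimal exponent is the anomalous exponent of the Aronson--Graveleau focusing solution, and the estimate holds at this exponent without loss. In the same range we find all the powers of the pressure that become Lipschitz, and we prove that at every vacuum point the rescaled solution converges either to a focusing solution or to zero. No symmetry is assumed. The proof rests on a monotonicity formula in which each level of the solution carries its own Gaussian weight.
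\end{abstract}

\section{Introduction}

We study the regularity of nonnegative weak solutions of
\begin{equation}\label{pme}
\partial_t n=\frac1m\Delta n^m,\qquad m>1,\quad x\in\R^d,\quad d\ge2 .
\end{equation}
We write $\gamma=m-1$. The pressure $p=n^\gamma$ satisfies $\partial_tp=p\Delta p+\gamma^{-1}|\nabla p|^2$. Up to the unit of time, this is the drift-free equation considered by David and Santambrogio \cite{DS}, who estimate
\begin{equation}\label{quantity}
\sup_x\,p(t,x)^b\,|\nabla p(t,x)|^2 .
\end{equation}
For $b\ge0$, a bound on \eqref{quantity} makes $p^{1+b/2}$ Lipschitz, and hence makes $p$ H\"older continuous with exponent $2/(2+b)$. We look for the smallest admissible $b$, and thus for the optimal regularity of \eqref{pme}.

\subsection{Historical remarks and recent results}

\smallskip\noindent\textbf{Regularity of the pressure.}
In one dimension the pressure is Lipschitz \cite{Ar}. In higher dimensions it is H\"older continuous \cite{CF,DF}, with an exponent that comes from an iteration and is not explicit. For compactly supported data it becomes Lipschitz after a sufficiently long time \cite{CVW}. Improved estimates at vacuum points for $m$ close to $1$ are given in \cite{PS}.

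\smallskip\noindent\textbf{The focusing solution.}
Aronson and Graveleau \cite{AG} found a self-similar solution that fills a spherical hole. When the hole closes, its pressure is $c|x|^\ep$, where $\ep=\ep(m,d)\in(0,1)$ is determined by a connection problem for an ODE; see also \cite{AGV}. No general estimate can therefore have an exponent larger than $\ep$. Angenent and Aronson \cite{AA1} proved that this solution describes radial hole filling.

The natural question is whether any solution can be less regular than this one; see \cite[Chapter 19]{V} for the background. The radial theory uses intersection numbers, which are not available in general. Moreover, radial focusing is unstable, and non-radial self-similar solutions bifurcate from it \cite{AA2,AABL}. We know of no published determination of the optimal exponent for $d\ge2$.

\smallskip\noindent\textbf{Comparison with the Bernstein technique.}
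The estimates of B\'enilan \cite{B} and of \cite{DS} require $\gamma^2(d-1)<1$, and \cite{DS} covers the exponents with $|\gamma b-1|<\sqrt{1-\gamma^2(d-1)}$. For fixed $m$ this range disappears as $d$ grows. We work on the other side of that threshold, from which we are separated by a factor of order $\log d$, and we obtain the exact range of $b$.

We replace the pointwise argument by an integral one. The adjoint of the equation linearized at the focusing solution provides a linear functional whose derivative has the right sign near the hole, and the wrong sign far from it. We correct it by a convex term and control the errors with a Poincar\'e inequality. The linearization was studied in \cite{AA2}. Gaussian weights in similarity variables go back to \cite{GK,Hu}, and treating each level as a linear heat equation is the idea of the kinetic formulation \cite{CP}. The Poincar\'e inequality is proved by the coarea argument of Maz'ya and Cheeger.

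We do not settle the question for all pairs $(m,d)$. In particular, the physical dimensions are not covered, and we do not compute $C_0$.

\subsection{Preliminaries and assumptions}

\smallskip\noindent\textbf{Time-dependent scaling.}
Put $\sigma=\ep/\gamma$, $\alpha=2-\ep$ and $\mu=m/\gamma$. For $A>0$, the substitution
\begin{equation}\label{scaling}
n(t,x)=A\lambda^\sigma u(\tau,x/\lambda),\qquad \lambda=e^{-\tau},\qquad t=-A^{-\gamma}\lambda^\alpha/\alpha
\end{equation}
turns \eqref{pme} into
\begin{equation}\label{resc}
\partial_\tau u=\frac1m\Delta u^m-y\cdot\nabla u+\sigma u .
\end{equation}
We write $r=|y|$. By \cite{AG} (see also \cite[Section 19.2]{V}), $\ep\in(0,1)$ is the exponent for which \eqref{resc} has a radial stationary weak solution $G$ with the following properties. Its pressure $P=G^\gamma$ vanishes for $r\le1$, is positive for $r>1$, and is $C^1$ on $[1,\infty)$ with $P'(1)=\gamma$. Moreover $r^{-\ep}P$ has a positive limit at infinity. We denote by $\cG_A$ the solution of \eqref{pme} obtained from $u=G$, and set $\cG_0=0$.

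\smallskip\noindent\textbf{Two known estimates.}
Let $Q_R=(-R,0]\times B_R$. If $0<n\le1$ is a smooth solution in $Q_1$, the local Aronson--B\'enilan estimate \cite[Theorem 3.3]{LNVV} gives $\gamma^{-1}|\nabla p|^2\le2\partial_tp+Cp$ in $Q_{1/2}$, with $C=C(m,d)$. Integration along a segment yields
\begin{equation}\label{harnack}
p(t,x)\le e^{C|t|}\Big(p(0,0)+\frac{\gamma|x|^2}{2|t|}\Big),\qquad (t,x)\in Q_{1/2},\ t<0 .
\end{equation}
We also use the smoothing effect of \cite{BCP}. There are $c,C>0$, depending on $m,d$, such that for $R\ge1$ the solution of the Cauchy problem satisfies
\begin{equation}\label{bcp}
\sup_{[1/4,1]\times B_R}n\le CR^{2/\gamma}\quad\text{if}\quad \int_{B_{R'}}n(0)\le c\,(R')^{d+2/\gamma}\ \text{ for all }R'\ge R .
\end{equation}

\smallskip\noindent\textbf{The focusing profile.}
A dot denotes $r\,\partial_r$. For $r>1$ define
\[
k=\dot G/G,\qquad \rho=\gamma k,\qquad Y=r^2/P,\qquad X=Y-k .
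\]
The equation for $G$ becomes
\begin{equation}\label{ode}
\begin{gathered}
\dot k=(k-\sigma)Y-k(d-2+mk),\qquad \dot Y=(2-\rho)Y,\\
\dot X=(2+\sigma)X+k(d+\sigma-mX).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:mono}
We have $k>\sigma$, $\dot k<0$, $\dot X>0$ and $X(1^+)=(d+\sigma)/m$.
\end{lemma}

\begin{proof}
Integrating the equation over $B_r$ gives $r^{d-2}G^mX=(d+\sigma)\int_1^rG(z)z^{d-1}dz$. Hence $X>0$, and $P\sim\gamma(r-1)$ gives the value of $X(1^+)$. Clearly $k\to\infty$ as $r\to1$. Away from the origin $\cG_1$ is smooth up to $t=0$, so $k\to\sigma$ and $Y\to\infty$ as $r\to\infty$. Since $\dot k<0$ whenever $0<k\le\sigma$, we get $k>\sigma$.

In the $(Y,k)$ plane, the line $\rho=2$ consists of an equilibrium and two transversal half-lines, crossed in opposite directions. Our orbit is unbounded at both ends, so by the Jordan curve theorem it meets each half-line at most once. Thus $\rho-2$ has exactly one zero, and $\dot k<0$ there. At a critical point of $k$ we have $\ddot k=(k-\sigma)(2-\rho)Y$. Critical points would therefore be strict maxima where $\rho>2$ and strict minima where $\rho<2$. Both are incompatible with the limits of $k$.

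At a critical point of $X$ we have $mX>d+\sigma$ and $\ddot X=\dot k(d+\sigma-mX)>0$. So if $\dot X\le0$ at some point, then $mX>d+\sigma$ there and $X$ decreases up to that point. This contradicts the value of $X(1^+)$.
\end{proof}

\smallskip\noindent\textbf{Assumption and notation.}
From now on we make the following assumption.

\begin{assumption}\label{ass}
$d\min(1,\gamma)^2\ge C_0\log d$, where $C_0$ is a large universal constant.
\end{assumption}

Set $\Lambda=md$. We write $a\lesssim b$ if $a\le\Lambda^Cb$, with a universal $C$ that does not depend on $C_0$. We write $a\asymp b$ if $a\lesssim b\lesssim a$. Let
\[
\omega=\Big(\frac3{m+2}\Big)^{1/4},\qquad j=\frac{d(1-\omega)}4,\qquad \eta=\omega^{j/2}.
\]
For a universal $c>0$ we have $1-\omega\ge c\min(1,\gamma)$ and $\log(1/\omega)\ge c\log m$. Hence, decreasing $c$,
\begin{equation}\label{eta}
\eta\le\Lambda^{-cC_0},
\end{equation}
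so $\eta$ absorbs the constants hidden in $\lesssim$. We may also take $d$, $\gamma\sqrt d$ and $(1-\omega)\sqrt d$ as large as we wish.

\begin{lemma}\label{lem:profile}
There is $r_1>1$ with $Y(r_1)=d\omega^2$ such that, setting $r_2=e^{1/d}r_1$,
\begin{align}
&\ep<\rho\le\eta,\qquad k-\sigma\lesssim\eta/Y&&\text{for }r\ge r_1,\label{outer}\\
&0<X\le d-4j,\qquad \rho^2\le-\dot\rho\le\rho(\rho+d)&&\text{for }1<r\le r_2.\label{inner}
\end{align}
\end{lemma}

\begin{proof}
Put $\hat Y=\alpha Y/2$. At the point where $\rho=4$, the inequality $\dot X>0$ reads $X<(d+\sigma)/(\frac{m+1}2-\frac\ep4)$. Since $\sigma<1/\gamma$, at that point
\[
\hat Y\le\frac{2(d+\sigma)}{m+1}+\frac4\gamma\le\frac{2d}{m+1}+\frac5\gamma\le d\omega^4 .
\]
The function $Y$ decreases until $\rho=2$, and then increases to infinity. On the increasing branch $\rho-\ep\le\alpha\rho/2$, so $\dot\rho\le-\rho(d-2-\hat Y)$. This is at most $-2j\rho$ while $\hat Y\le d\omega^3$. As $\hat Y$ goes from $d\omega^4$ to $d\omega^3$, $\log r$ increases by at least $\frac12\log(1/\omega)$. Afterwards, therefore, $\rho\le2\omega^j\le\eta$.

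In particular $\ep\le\eta$, $\sigma\le1$ and $\alpha/2\ge\omega$. We can then choose $r_1$ on the increasing branch, and $\rho(r_1)\le\eta$. The inequality $\dot k<0$ gives $(k-\sigma)Y\le k(d+mk)$, which completes \eqref{outer}.

For $r\le r_2$ we have $X\le Y(r_2)\le d\omega=d-4j$. Finally, $-\dot\rho=\rho(d-2-X+\rho)+\ep Y$ and $0\le\ep Y\le\rho(X+1)$.
\end{proof}

\subsection{Main results}

All the statements below are made under Assumption~\ref{ass}.

\smallskip\noindent\textbf{Lipschitz estimates.}

\begin{thm}[Optimal regularity]\label{thm:main}
Let $n$ be a weak solution of \eqref{pme} in $Q_1$, with $0\le n\le1$. There is $C=C(m,d)$ such that
\[
|\nabla p^{1/\ep}|+|\partial_tp^{\alpha/\ep}|\le C\qquad\text{a.e. in }Q_{1/2}.
\]
In particular, in $Q_{1/2}$,
\[
|p(t,x)-p(t',x')|\le C\big(|x-x'|^\ep+|t-t'|^{\ep/(2-\ep)}\big),
\]
and $n$ is H\"older continuous in space with exponent $\ep/\gamma$. None of these H\"older exponents can be increased.
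\end{thm}

\begin{corollary}[The exact range of $b$]\label{cor}
Let $b\ge2/\ep-2$. Every solution of the Cauchy problem with $0\le n(0)\in L^1(\R^d)$ satisfies
\[
\sup_x\,p^b|\nabla p|^2\le C\,t^{-1-\frac{d\gamma(b+1)}{d\gamma+2}}\qquad\text{for all }t>0,
\]
where $C$ depends on $m,d,b$ and the mass. For $b<2/\ep-2$ the estimate fails, even for bounded compactly supported data.
\end{corollary}

The decay rate is that of the Barenblatt solution, as in \cite{DS}.

\smallskip\noindent\textbf{Asymptotic behaviour.}
The focusing solution is the only way in which the optimal exponent can be attained. The next theorem is a counterpart of \cite{AA1} without symmetry.

\begin{thm}[Blow-up at a vacuum point]\label{thm:blowup}
Let $n$ be as in Theorem~\ref{thm:main}, with $n(0,0)=0$. There is $A\ge0$ such that, as $\lambda\to0$,
\[
\lambda^{-\sigma}n(\lambda^\alpha t,\lambda x)\to\cG_A(t,x)\qquad\text{locally uniformly in }(-\infty,0]\times\R^d .
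\]
\end{thm}

\begin{proposition}[Size of the optimal exponent]\label{prop:size}
For each fixed $m>1$,
\[
\lim_{d\to\infty}\frac1d\log\ep(m,d)=-\frac12\Big(\log m-1+\frac1m\Big).
\]
\end{proposition}

\smallskip\noindent\textbf{Structure of the paper.}
Section~\ref{sec:main} establishes the monotonicity formula, Proposition~\ref{prop:main}, and derives Theorem~\ref{thm:main} and Corollary~\ref{cor} from it. Section~\ref{sec:asym} contains the proofs of Theorem~\ref{thm:blowup} and Proposition~\ref{prop:size}.

\section{A monotonicity formula and the Lipschitz estimates}\label{sec:main}

We first build the functional and compute its derivative. We then estimate the regions $r<r_2$ and $r>r_2$ separately. Volume and surface integrals in $y$ are divided by $|\mathbb S^{d-1}|$.

\smallskip\noindent\textbf{The reference weight.}
For $r>1$ let $H'=r/P$ and $\Gamma=G^{m+1}e^{-H}$. We fix the constant in $H$ so that $r^d\Gamma=1$ at the radius $r>r_1$ where $Y=d$. We have
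\begin{equation}\label{logG}
r\partial_r\log(r^d\Gamma)=d-Y+(m+1)k=d-X+\mu\rho .
\end{equation}
This is nonnegative up to the normalization radius, and at least $4j$ until $Y=d\omega$ on the increasing branch. Hence $r_2^d\Gamma(r_2)\le e\,\omega^{2j}\le\eta$. By \eqref{inner}, $r^d\Gamma(\rho+d)^\mu$ increases on $(1,r_2]$. Consequently
\begin{equation}\label{Gin}
r^d\Gamma\le2\eta\,(1+\rho/d)^{-\mu}\ \text{ on }(1,r_2],\qquad \int_{1<r<r_2}(1+\rho)\Gamma\le\eta .
\end{equation}

\smallskip\noindent\textbf{The linear part.}
The functions $c^{-2/\gamma}G(cy)$ are stationary solutions of \eqref{resc}. Differentiating in $c$, we find that $h=G^m(1-\rho/2)$ solves $\Delta h-H'h'+(\rho+\sigma)h/P=0$. Thus $\varphi_0=e^{-H}h$ satisfies, for $r>1$,
\begin{equation}\label{adjoint}
P\Delta\varphi_0+\dv(y\varphi_0)+\sigma\varphi_0=0 .
\end{equation}
Evaluating the last two terms by \eqref{ode} gives
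\begin{equation}\label{V0}
G^m\Delta\varphi_0=\Gamma V_0,\qquad V_0=\frac\alpha2X-d-\sigma .
\end{equation}
It follows that $\dot\varphi_0/\varphi_0\to-(d+\sigma)$ as $r\to1$. Hence $\varphi_0(1^+)=-\varphi_1$ for some $\varphi_1>0$, and $\Delta\varphi_0$ is bounded near $r=1$.

We extend $\varphi_0$ to a $C^1$ function on $\R^d\setminus\{0\}$ by
\[
\varphi_0=-\varphi_1\big(a\,r^{2-d}-(a-1)r^{-1}\big)\quad\text{for }r<1,\qquad a=1+\frac{2+\sigma}{d-3}\le2 .
\]
In the unit ball,
\begin{equation}\label{hole}
\begin{gathered}
\Delta\varphi_0=-(2+\sigma)\varphi_1r^{-3}+c_*\delta_0,\\
\dv(y\varphi_0)+\sigma\varphi_0=-a(2+\sigma)\varphi_1(r^{2-d}-r^{-1}),
\end{gathered}
\end{equation}
with $c_*>0$. The Dirac mass is the term through which the vanishing of the solution at the origin will be used.

\smallskip\noindent\textbf{The convex correction.}
For $r>1$ and $u\ge0$ we use the variables
\[
s=u/G,\qquad q=s^\gamma,\qquad \beta=1-1/q\in[-\infty,1),\qquad F(s)=\frac{s^m-1}m-(s-1).
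\]
Note that $F\ge0$, $F'=q-1$ and $ds=\gamma^{-1}sq\,d\beta$. For $r\ge r_1$ put $\delta=(r_1/r)^j$ and $\chi=(1-\delta)(1-\rho/2)$. By Lemma~\ref{lem:mono}, $\chi$ is increasing. Define
\begin{equation}\label{theta}
\theta(r,\beta)=\int_{r_1}^r\big(e^{\beta(H(r)-H(r'))}-1\big)\,d\chi(r'),
\end{equation}
and set $\chi=\theta=0$ for $r<r_1$. We also regard $\theta$ as a function of $(r,s)$. It is nondecreasing in $s$, it vanishes at $s=1$, and
\begin{equation}\label{thetar}
\partial_r\theta=\beta H'(\theta+\chi),\qquad \theta\ge-\chi .
\end{equation}
Our functional is
\[
\cE[u]=\int_{\R^d}\varphi_0(u-G)+\int_{r>r_1}\Psi(r,s),\qquad \Psi(r,s)=\Gamma\int_1^s\theta(r,s')\,ds'\ge0 .
\]
The derivative of its integrand with respect to $u$ is $\varphi=\varphi_0+G^me^{-H}\theta$. By \eqref{thetar}, $\varphi>0$ for $r>r_1$.

We measure the distance from $u$ to $G$ by
\begin{gather*}
\cI=\varphi_1\int_{r<1}\Big(\frac{u^m}m+(r^{2-d}-r^{-1})u\Big)+\int_{1<r<r_2}\Gamma F(s),\\
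\cN_+=\int_{\{r>r_2,\ s>1\}}\Psi,\qquad \cN_-=\int_{r>r_2}\Gamma Yf^2,
\end{gather*}
where $f=\min(\beta_-,b_0,1/Y)$, $\beta_-=\max(-\beta,0)$ and $b_0=1/(4d)$. These three quantities vanish together only when $u=G$.

We call $u$ \emph{admissible} on a time interval if it is a bounded Lipschitz weak subsolution of \eqref{resc}, bounded away from zero, which is a smooth solution for $r<r_2$ and satisfies
\begin{equation}\label{growth}
u^\gamma\le2m\max(1,r^2).
\end{equation}

\begin{proposition}\label{prop:main}
We have $\cE[0]<0$. If $u$ is admissible, then for a.e.\ $\tau$
\[
\frac{d\cE}{d\tau}+\eta\,(\cI+\cN_++\cN_-)\le\cE^2+C(m,d)\,u(\tau,0)^m .
\]
\end{proposition}

\smallskip\noindent\textbf{The main computation.}
We test \eqref{resc} with $\varphi$, which is positive wherever $u$ is only a subsolution. Since $s<1$ for large $r$, the decay of $e^{-H}$ justifies all integrations by parts.

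Consider first $\varphi_0$. We subtract the corresponding identity for the stationary solution $G$. By \eqref{adjoint} and \eqref{V0}, the region $r>1$ contributes $\int\Gamma V_0F(s)$. The contribution of $r<1$ is read from \eqref{hole}.

For the other part of $\varphi$, we write the right-hand side of \eqref{resc} as
\[
G^{-m}\dv(G^{2m}q\nabla s)-G\,y\cdot\nabla s+G(k-\sigma)(s^m-s).
\]
By \eqref{thetar}, at fixed $s$,
\[
q\,\partial_r(e^{-H}\theta)+H'e^{-H}\theta=(q-1)H'e^{-H}\chi .
\]
Testing with $G^me^{-H}\theta$ therefore gives
\[
-\cD+\int\dv(\Gamma\chi y)F(s)+\int\Gamma(k-\sigma)\theta\,(s^m-s),\qquad \cD=\int\Gamma Pq\,\theta_s|\nabla s|^2 .
\]
The total coefficient of $\Gamma F$ is $V=V_0+\Gamma^{-1}\dv(\Gamma\chi y)$. For $r>r_1$ we have $\Gamma\chi=(1-\delta)G\varphi_0$, and \eqref{adjoint} yields
\[
V=\delta\big(V_0+j(1-\rho/2)\big)+\chi\,(k-\sigma)\le\delta(Y-d+j)+k-\sigma .
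\]
By Lemma~\ref{lem:profile}, $V\le-1$ for $1<r<r_2$. For $r>r_2$, the term $\delta(Y-d+j)$ is negative as long as $Y\le d\omega$. For $Y\ge d\omega$ we have $\delta\le(d\omega^2/Y)^{j/2}\le\eta(d/Y)^2$. Hence $V\lesssim\eta/Y$ for $r>r_2$, and we obtain
\begin{equation}\label{computation}
\begin{gathered}
\frac{d\cE}{d\tau}\le-\cD-\cI+\Lambda^C\eta\,\mathcal R+C(m,d)\,u(\tau,0)^m,\\
\mathcal R=\int_{r>r_2}\frac{\Gamma F}Y+\int_{r>r_1}\frac{\Gamma\theta\,(s^m-s)}Y .
\end{gathered}
\end{equation}

We shall use the following elementary bounds:
\begin{gather}
F\asymp\min(1,\beta^2)\ \text{ for }s\le1,\qquad F\asymp sq\beta^2\ \text{ for }s\ge1,\label{F}\\
\xi|s-1|\le F(s)+\Lambda\xi^2(1+\xi)^{(\mu-2)_+}\qquad\text{for }\xi\ge0 .\label{young}
\end{gather}
For $s\le1$, both follow from $\min(1,\gamma)(1-s)\le1-q\le m(1-s)$. For $s\ge1$, the upper bound in \eqref{F} follows from $F\le(s-1)(q-1)$. The lower bound follows by integrating $F'$ over the levels within distance $\beta\min(1,\gamma)/(2q)$ below $\beta$. Finally, the Legendre transform $\sup_s[\xi(s-1)-F]$ equals $((1+\xi)^\mu-1)/\mu-\xi$, which gives \eqref{young}.

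\subsection{The inner region}

Let $\cE_{\rm in}$ be the contribution of $r<r_2$ to $\cE$.

\begin{lemma}\label{lem:in}
$|\cE_{\rm in}|\lesssim\sqrt{\cI}+\cI$. The contribution of $r<r_2$ to $\mathcal R$ is $\lesssim\cI$.
\end{lemma}

\begin{proof}
On $[r_1,r_2]$ we have $H-H(r_1)\le1$, so $|\theta|\le2\min(1,|\beta|)$. The second claim then follows from \eqref{F}. For the first, it suffices to prove
\[
\kappa|\cE_{\rm in}|\le\cI+\Lambda^C\kappa^2\qquad\text{for }0<\kappa\le d^{-2}.
\]

For $1<r<r_2$, the integrand of $\cE$ is bounded in absolute value by $\Gamma(3+\rho)|s-1|$. Apply \eqref{young} with $\xi=\kappa(3+\rho)$, and note that $1+\xi\le(1+3\kappa)(1+\rho/d)$. Use \eqref{Gin} and, where $\rho\ge1$, the inequality $dr/r\le|d\rho|/\rho^2$ from \eqref{inner}. The remainder is then
\[
\lesssim\kappa^2\Big(1+\int_1^\infty\rho^{-\min(\mu,2)}d\rho\Big)\lesssim\kappa^2 .
\]

For $r\le1-2\kappa$ we have $\kappa|\varphi_0|u\le\varphi_1(r^{2-d}-r^{-1})u$. For $1-2\kappa<r<1$,
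\[
\kappa|\varphi_0|u\le4\kappa\varphi_1u\le\varphi_1\big(u^m/m+(4\kappa)^\mu\big).
\]
This layer leaves a remainder of at most $8\kappa^2\varphi_1(4\kappa)^{1/\gamma}$. As $r\to1$ we have $G^{-1}\sim(\rho/\gamma)^{1/\gamma}$, so \eqref{Gin} gives
\[
\varphi_1=\lim_{r\to1}\frac{\Gamma\rho}{2G}\le d\,(d/\gamma)^{1/\gamma}.
\]
Since $4\kappa\le\gamma/d$, the remainder is at most $8d\kappa^2$.
\end{proof}

\subsection{The outer region}

Throughout this subsection $r>r_2$. There $Y\gtrsim1$ and $q\le2mY$, by \eqref{growth}. Put
\[
K(r)=\int_{r_1}^r\chi\,dH=\int_{r_1}^r\big(H(r)-H(r')\big)\,d\chi(r').
\]
Since $dH=dY/(2-\rho)$ and $\chi\ge(1-\delta)/2$, we have
\begin{equation}\label{K}
H-H(r_1)\le Y,\qquad K\asymp Y,\qquad K\ge\frac{1-\omega}8\,Y\ \text{ if }Y\ge d-\sqrt d .
\end{equation}
The last bound uses $\chi\ge1/2$ for $Y\ge d\omega$.

\begin{lemma}\label{lem:levels}
If $1<q\le2mY$, then $\theta\ge\beta K$ and
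\begin{equation}\label{Psi}
\Psi\gtrsim\frac{\Gamma\theta sq}{Y+1/\beta},\qquad \Gamma\Big(\frac{\theta^2}{\theta_s}+F+\frac{\theta(s^m-s)}Y\Big)\lesssim\Psi .
\end{equation}
Moreover, the contribution of $r>r_2$ to $\mathcal R$ is $\lesssim\cN_++\cN_-$.
\end{lemma}

\begin{proof}
Write $z=H(r)-H(r')\in[0,Y]$ in \eqref{theta}. For $x\ge0$ we have
\[
x\le e^x-1\le xe^x\le(1+x)(e^x-1).
\]
This gives $\theta\ge\beta K$ and $1/\beta\le\theta_\beta/\theta\le Y+1/\beta$. Chebyshev's inequality for the increasing functions $z$ and $e^{\beta z}-1$ also gives $\theta_\beta\ge K\theta$. Hence $\theta_\beta/\theta\asymp Y+1/\beta$.

On the interval of levels of length $\Lambda^{-2}/(Y+1/\beta)$ ending at $\beta$, each of $\theta,s,q$ varies by at most a universal factor. Here we use $q\le2mY$. Integrating over this interval proves the first inequality in \eqref{Psi}. The second follows from the first, from \eqref{F}, and from $s^m-s=sq\beta$.

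For $s<1$ we have $|\theta|\le\min(1,Y|\beta|)$. Therefore
\[
\frac{F+\theta(s^m-s)}Y\lesssim\min(1/Y,\beta^2)\lesssim Yf^2 .\qedhere
\]
\end{proof}

At the level $q\ge1$, the weight $\Gamma\theta$ is concentrated near $Y=dq$. Let $q_*=1$ if $q\le1+1/d$, and $q_*=q$ otherwise. Define the shell
\[
S_q=\{r>r_2:\ d-\sqrt d\le Y/q_*\le d+3\sqrt d\}.
\]
We say that a set is \emph{small in $S_q$} if it occupies at most half of $S_q$ for the measure $r^{-d}dy$.

\begin{lemma}\label{lem:cheeger}
Let $w=\Gamma\theta(\cdot,\beta)$ for a fixed level $q>1$, or let $w=\Gamma K$ and $q=1$. Let $\Omega=\{r_2<r<R\}\supset S_q$, with $R\le\infty$. Then $r^dw$ is constant on $S_q$ up to a universal factor, and $\int_\Omega w\lesssim\int_{S_q}w$. If $U$ has locally finite perimeter and is small in $S_q$, then
\[
\int_{U\cap\Omega}w\lesssim\int_{\Omega\cap\partial^*U}w\sqrt{qP}.
\]
\end{lemma}

\begin{proof}
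By \eqref{logG}, \eqref{thetar} and $\theta\ge\beta K$,
\[
L:=r\partial_r\log(r^dw)=d-Y/q+\ell,\qquad 0\le\ell\le1+Y/K .
\]
By \eqref{K}, $\ell\le\sqrt d$ when $Y\ge d-\sqrt d$. Thus $L\ge\sqrt d$ before the shell, and $L\le-\frac12\sqrt{Y/q}$ beyond it. On the shell $|L|\le C\sqrt d$, and $\log r$ ranges over an interval of length comparable to $d^{-1/2}$. This proves the first claim.

Let $\xi=-d^{-1/2}$ before the shell and $\xi=(Y/q)^{-1/2}$ beyond it, and interpolate linearly in $\log r$. Then $r|\xi|\le2\sqrt{qP}$. Moreover $\dv(w\xi y)=w(\xi L+\dot\xi)$ is at most $-w/2$ off the shell, and at most $Cw$ on it. The field $w\xi y$ points out of $\Omega$ on $\partial\Omega$. The divergence theorem gives, for any $U$ of locally finite perimeter,
\[
\int_{U\cap\Omega}w\le C\int_{\Omega\cap\partial^*U}w\sqrt{qP}+C\int_{U\cap S_q}w .
\]
Taking $U=\Omega$ proves the second claim.

In the coordinates $(\log r,y/r)$, the shell is the product of a short interval and the unit sphere. Its relative isoperimetric inequality holds with a universal constant. If $U$ is small, the last integral is therefore at most $C\int_{S_q\cap\partial^*U}wr$. On the shell, $r\le2\sqrt{dqP}$.
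\end{proof}

In particular $\int_{r>r_2}\Gamma Y\asymp1$. We write $\cE=\cE_{\rm in}+\cE_+-\cE_-$, where $\cE_+$ and $-\cE_-$ are the contributions of $\{r>r_2,s>1\}$ and $\{r>r_2,s<1\}$. Since $\varphi>0$, we have $\cE_\pm\ge0$.

Let $\bar b$ be a median of $\beta$ on $S_1$, truncated to $[-b_0,b_0]$, and let $\bar b_\pm$ be its positive and negative parts. Then
\begin{equation}\label{Epm}
\bar b_\pm\lesssim\cE_\pm,\qquad \cE_-\lesssim\sqrt{\cN_-},\qquad \cN_+\le\cE_+\lesssim\sqrt{\cN_+}+\cN_+ .
\end{equation}
For the first bound, note that $1-\rho/2+\theta\ge1/4$ on $S_1$ at all levels $\beta\ge-b_0$. For the second, use $(1-s)_+\lesssim Yf$ and Cauchy--Schwarz. For the third, use \eqref{young} with constant $\xi\le1/\mu$, together with \eqref{Psi}.

\begin{lemma}\label{lem:poincare}
$\cN_++\cN_-\lesssim\cH$, where $\cH=\cD+\cI+\cE^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:in},
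\begin{equation}\label{balance}
|\cE_+-\cE_-|\lesssim\sqrt{\cH}+\cH .
\end{equation}
Since $\cN_-\lesssim1$, \eqref{Epm} and \eqref{balance} give $\cN_++\cN_-\lesssim1+\cH$. We may therefore assume that $\cH\le\Lambda^{-C_1}$, for a large universal $C_1$.

\emph{Negative levels.} By the layer-cake formula,
\[
\cN_-\asymp\int_0^{b_0}b\int_{\{r>r_2,\ Y<1/b,\ \beta<-b\}}\Gamma K\;db .
\]
The levels $b<\bar b_-$ contribute $\lesssim\bar b_-^2$. For $b>\bar b_-$, the set $\{\beta<-b\}$ is small in $S_1$. We apply Lemma~\ref{lem:cheeger} in $\{r>r_2,Y<1/b\}$, and then the coarea formula. These levels contribute
\[
\lesssim\int_Z\Gamma K|\beta|\sqrt P\,|\nabla\beta|,\qquad Z=\{r>r_2,\ 0<-\beta<\min(b_0,1/Y)\}.
\]
On $Z$ we have $s,q\ge1/2$ and $\theta_\beta\ge K/e$. By Cauchy--Schwarz, the integral is $\lesssim\sqrt{\cN_-\cD}$. Hence
\begin{equation}\label{Nminus}
\cN_-\lesssim\cD+\bar b_-^2 .
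\end{equation}
If $\bar b>0$, then \eqref{Nminus}, \eqref{Epm} and \eqref{balance} give $\bar b\lesssim\cE_+\lesssim\sqrt{\cH}$. In all cases, therefore, $\bar b_+^2\lesssim\cH$.

\emph{Positive levels.} For $0<b\le1$, let $\cN_+(b)$ denote $\cN_+$ computed with $\min(\beta,b)$ in place of $\beta$. This is a continuous function of $b$. Call a level $b\in[b_0,1)$ \emph{large} if $\{\beta>b\}$ is not small in $S_{1/(1-b)}$. At a large level, \eqref{Psi} and Lemma~\ref{lem:cheeger} give
\begin{equation}\label{large}
\cN_+(b)\gtrsim\int_{S_{1/(1-b)}}\Gamma\theta(\cdot,b)\gtrsim\int_{r>r_2}\Gamma\theta(\cdot,b)\ge b_0\int_{r>r_2}\Gamma K\gtrsim1 .
\end{equation}
Let $b_1$ be the infimum of the large levels, with $b_1=1$ if there are none. We write $\cN_+(b_1)$ as an integral over levels of the $\Gamma\theta$-measure of the superlevel sets of $s$.

The levels $b<\bar b_+$ contribute $\lesssim\bar b_+^2$, because $\int_{r>r_2}\Gamma\theta(\cdot,b)\lesssim\int_{S_1}\Gamma\theta(\cdot,b)\lesssim b$ for $b\le b_0$. At the other levels below $b_1$, the superlevel sets are small. By Lemma~\ref{lem:cheeger}, the coarea formula and \eqref{Psi}, these levels contribute
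\[
\lesssim\int_{\{r>r_2,\ 0<\beta<b_1\}}\Gamma\theta\sqrt{qP}\,|\nabla s|\lesssim\sqrt{\cD\,\cN_+(b_1)} .
\]
Hence $\cN_+(b_1)\lesssim\cD+\bar b_+^2\lesssim\cH$. If $C_1$ is large enough, \eqref{large} and continuity show that there is no large level. Thus $\cN_+\lesssim\cH$.

Finally, \eqref{Epm} and \eqref{balance} give $\bar b_-\lesssim\cE_-\lesssim\sqrt{\cH}$, and \eqref{Nminus} concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:main}}

Lemmas~\ref{lem:in}, \ref{lem:levels} and \ref{lem:poincare} give
\[
\mathcal R+\cI+\cN_++\cN_-\lesssim\cD+\cI+\cE^2 .
\]
We insert this in \eqref{computation} and use \eqref{eta}. The differential inequality follows for $C_0$ large.

For $u=0$ we have $\cE_+=0$ and $\cE_-\gtrsim1$, while $|\cE_{\rm in}|\le3\eta$ by \eqref{Gin}. Hence $\cE[0]<0$. \qed

\subsection{Proof of the main result}

From now on, constants may depend on $m$ and $d$. We first turn a bound on $\cE$ into a pointwise bound.

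\begin{lemma}\label{lem:sup}
Let $n$ be a bounded nonnegative subsolution of \eqref{pme} in $(-1,0]\times\R^d$, and define $u$ by \eqref{scaling}. Suppose that \eqref{growth} holds and $\cE[u]\le1$ at some time $\tau$. Then, with $\lambda=e^{-\tau}$,
\[
n\le CA\lambda^\sigma\qquad\text{in }[-A^{-\gamma}\lambda^\alpha/4,0]\times B_\lambda .
\]
\end{lemma}

\begin{proof}
By \eqref{growth}, $|\cE_{\rm in}|\le C$. Since also $\cE_-\le C$, we get $\cN_+\le C$.

Fix $\kappa>0$, and consider a point where $u^\gamma\ge\kappa r^2$ and $r$ is large. At the levels $s'\in[s/2,s]$ we have $q'\ge2^{-\gamma}\kappa Y$. Hence
\[
e^{-H}\theta\ge\chi(r_2)\big(e^{-H(r_2)}e^{-Y/q'}-e^{-H}\big)\ge c_\kappa>0 .
\]
Thus $\Psi\ge c_\kappa u$ at such points, after decreasing $c_\kappa$. It follows that
\[
\int_{B_R}u\le C\kappa^{1/\gamma}R^{d+2/\gamma}+C_\kappa\qquad\text{for all }R\ge1 .
\]
Choose $\kappa$ small and then $R$ large. By \eqref{bcp}, the solution of \eqref{pme} with datum $u(\tau)$ is bounded by $C$ on $[1/4,1]\times B_1$. Since $1/2<1/\alpha<1$, comparison and scaling give the claim.
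\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Bounded weak solutions are continuous. By lifting the boundary data, they are locally uniform limits of smooth positive solutions. After a slight rescaling, we may thus assume that $n$ is smooth and positive on $\overline{Q_1}$.

\emph{Extension.} The function $\underline n=(2^{d-2}-|x|^{2-d})_+^{1/m}$ is a stationary subsolution. It vanishes in $B_{1/2}$ and exceeds $1$ outside $B_{3/4}$. Replace $n$ by $\max(n,\underline n)$ in $B_1$, and by $\underline n$ outside. We obtain a Lipschitz subsolution in the whole space, with $p\le2^d$, which is unchanged in $B_{1/2}$.

Define $u$ by \eqref{scaling}, and put $\vartheta(\tau)=n(0,0)/(A\lambda^\sigma)$. Suppose that
\begin{equation}\label{range}
\lambda\le\frac1{2r_2},\qquad A^{-\gamma}\lambda^\alpha\le c,\qquad \vartheta\le1,
\end{equation}
with $c$ small. For $|x|<1/2$, \eqref{harnack} gives $u^\gamma\le2\vartheta^\gamma+2\gamma r^2$. For $|x|\ge1/2$ we have $u^\gamma\le2^{d+2}c\,r^2$. Therefore $u$ is admissible, and Proposition~\ref{prop:main} gives
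\begin{equation}\label{riccati}
\frac{d\cE}{d\tau}+\eta(\cI+\cN_++\cN_-)\le\cE^2+C_2\vartheta^m .
\end{equation}

\emph{The functional stays small.} The function $g=4C_2\vartheta^m/(m\sigma)$ satisfies $g'=m\sigma g$. Hence $g'>g^2+C_2\vartheta^m$ as long as $\vartheta\le\vartheta_0$, where $\vartheta_0\le1$ is chosen so that $g\le\min(1,m\sigma/2)$. By ODE comparison, in the range \eqref{range},
\begin{equation}\label{barrier}
\cE(\tau_0)\le0\quad\Longrightarrow\quad\cE(\tau)\le g(\tau)\quad\text{for }\tau\ge\tau_0\text{ with }\vartheta(\tau)\le\vartheta_0 .
\end{equation}
Take $e^{-\tau_0}=1/(2r_2)$. As $A\to\infty$, $u(\tau_0)\to0$ uniformly, so $\cE(\tau_0)\to\cE[0]<0$. We may thus fix $A=A(m,d)$ such that \eqref{range} holds at $\tau_0$ and $\cE(\tau_0)<0$.

Lemma~\ref{lem:sup} now applies at every small scale with $\lambda^\ep\ge Cp(0,0)$. Since the cylinders are nested, we conclude that
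\begin{equation}\label{growthp}
\sup_{(-\lambda^\alpha,0]\times B_\lambda}p\le C\big(p(0,0)+\lambda^\ep\big)\qquad\text{for }0<\lambda\le1 .
\end{equation}

\emph{Derivative bounds.} Choose $\lambda^\ep=p(0,0)$. The pressure $\lambda^{-\ep}p(\lambda^\alpha t,\lambda x)$ is bounded by $C$ in $Q_1$ and equals $1$ at the origin. By the H\"older estimate of \cite{DF}, it is at least $1/2$ in a cylinder of fixed size. Interior estimates for uniformly parabolic equations then bound its derivatives at the origin. Scaling back,
\[
|\nabla p|\le Cp^{1-1/\ep},\qquad|\partial_tp|\le Cp^{1-\alpha/\ep}\qquad\text{at }(0,0).
\]
Translation and scaling give the same bounds throughout $Q_{1/2}$. These are the stated Lipschitz estimates, and they pass to the limit of the approximations.

Finally, the pressure of $\cG_1$ equals $c|x|^\ep$ at $(0,x)$ and vanishes at $(-|x|^\alpha/\alpha,x)$. This shows that the exponents are optimal.
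\end{proof}

\subsection{Proof of Corollary~\ref{cor}}

Let $M=\|p(t/2)\|_\infty$. We apply Theorem~\ref{thm:main}, after scaling, in a cylinder of duration $t/2$ and radius $\sqrt{Mt/2}$. This gives $p^b|\nabla p|^2\le CM^{b+1}/t$ for $b=2/\ep-2$, and hence for all larger $b$. The classical bound $M\le Ct^{-d\gamma/(d\gamma+2)}$ (see \cite{V}) gives the decay rate.

By \cite{AA1}, there are bounded, compactly supported radial solutions whose rescalings at the focusing point converge to some $\cG_A$ with $A>0$. If the estimate held for one of them with $b<2/\ep-2$, its pressure would be H\"older continuous in space, uniformly near the focusing time, with an exponent larger than $\ep$. The rescalings would then converge to zero, a contradiction. \qed

\section{Asymptotic behaviour}\label{sec:asym}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
Extend $n$ as in the proof of Theorem~\ref{thm:main}. Let $u_A$ be given by \eqref{scaling}, and put $\cE_A(\tau)=\cE[u_A(\tau)]$. We approximate $n$ by positive solutions. Since $n(0,0)=0$, the functions $\vartheta$ of the approximations tend to zero on bounded intervals of $\tau$. For each $A$ and all large $\tau$, we obtain three facts:
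\begin{itemize}
\item $u_A$ satisfies \eqref{growth};
\item \eqref{riccati} holds in integrated form, with $\vartheta=0$;
\item by \eqref{barrier}, if $\cE_A(\tau)<0$, then $\cE_A\le0$ at all later times.
\end{itemize}
Let $J$ be the set of $A>0$ such that $\cE_A(\tau)\le0$ for all large $\tau$. It contains all large $A$. If $A\notin J$, then $\cE_A(\tau)\ge0$ for all large $\tau$. Put $A_*=\inf J$.

By Theorem~\ref{thm:main}, the rescalings of $n$ are locally equicontinuous and bounded by $C(|x|+|t|^{1/\alpha})^\sigma$. Let $n_\infty$ be any limit as $\lambda\to0$. The growth bound makes $s$ bounded for $r\ge r_1$, locally uniformly in $A>0$. By dominated convergence, the functionals pass to the limit, and the limits $\cE_A^\infty(\tau)$ are continuous in $A$.

Suppose that $A_*>0$. We have $\cE_A^\infty\le0$ for $A\in J$, and $\cE_A^\infty\ge0$ for $A<A_*$. Hence $\cE_{A_*}^\infty\equiv0$. The integrated inequality and Fatou's lemma give $\cI+\cN_++\cN_-=0$ for $n_\infty$ at almost every time. Thus $n_\infty=\cG_{A_*}$.

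If $A_*=0$, we apply Lemma~\ref{lem:sup} with $A\in J$ tending to zero, and find $n_\infty=0$. In both cases the limit does not depend on the sequence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:size}]
Fix $m$. At the point where $\rho=\sqrt d$, the inequality $\dot X>0$ gives $Y\le d/m+o(d)$. On the other hand, $Y>X>d/m$ everywhere. Hence $Y=d/m+o(d)$ at its minimum, where $\rho=2$.

Let $r'<r_1$ be the point where $\rho=1/d$. Up to $r'$ we have $-\dot\rho\ge\rho(d-2-X)\ge cd\rho$. So $\log r$ increases by $O(d^{-1}\log d)$ between the minimum of $Y$ and $r'$, and $Y(r')=d/m+o(d)$.

For $r\ge r'$, the function $R=\rho-\ep$ satisfies
\[
\dot R=-W R-\ep\,(d+O(1)),\qquad W=d-Y+O(1),
\]
and $dr/r=(1+O(1/d))\,dY/(2Y)$. Let $r''>r'$ be the point where $Y=2d$. There $\dot k<0$ gives $0<R\le2\ep$. With $\Theta(r)=\int_{r'}^rW\,dz/z$, variation of constants yields
\[
\frac1d-\ep=R(r'')e^{\Theta(r'')}+\ep\,(d+O(1))\int_{r'}^{r''}e^{\Theta}\,\frac{dr}r=\ep\,e^{\max\Theta+o(d)} .
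\]
The result follows, since
\[
\max\Theta=\int_{d/m}^d\frac{d-Y}{2Y}\,dY+o(d)=\frac d2\Big(\log m-1+\frac1m\Big)+o(d).\qedhere
\]
\end{proof}

\end{document}
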